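\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\UP}{\mathsf{UP}}
\newcommand{\coUP}{\mathsf{coUP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\ttable}{\mathsf{tt}}

\begin{document}

\title{{\bf $\Ptime$ versus $\NP\cap\coNP$\\ relative to a random oracle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer a question asked by Bennett and Gill in 1981: relative to a random
oracle $R$, with probability 1, $\Ptime^R\ne\NP^R\cap\coNP^R$. This was known
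under the assumption $\UP\not\subseteq\RP$. With no assumption, we show that for
almost every $R$ there is a language $L$ with the following properties.
\begin{itemize}
\item[1.] {\bf Unique witnesses.} $L\in\UP^R\cap\coUP^R$.
\item[2.] {\bf Hardness.} For each $\epsilon>0$, every classical or quantum
algorithm with $2^{N^{1-\epsilon}}$ queries and $N^{1-\epsilon}$ bits of advice
fails to decide $L$ on all but finitely many input lengths $N$.
\end{itemize}
Item 2 does not restrict the computation between queries, so it also refutes a
conjecture of Tardos that the two classes coincide in the query model. The same
method separates $\Delta^p_d$ from $\Sigma^p_d\cap\Pi^p_d$ relative to a random
oracle, for every $d\ge 1$.

The proof resembles a step from the work of Pich and Santhanam on automatability.
If a disjunction of $\coNP$ statements is available as an axiom, then assignments
falsifying all disjuncts but one form a short proof of the remaining one.
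\end{abstract}

\section{Introduction}

Hardness in $\NP\cap\coNP$ is usually taken as a sign of mathematical structure,
and a random oracle is the standard model of hardness without structure. Whether
the latter can produce the former is one of the oldest questions about relativized
computation.
\bigskip

\noindent {\bf Random oracles.} Bennett and Gill \cite{BG} proved that
$\Ptime^R\ne\NP^R\ne\coNP^R$ for almost every oracle $R$. Their test language
asks whether a block of exponentially many cells contains a marked cell. It is
now known that the whole polynomial hierarchy is infinite relative to almost
every oracle \cite{RST}. Bennett and Gill also asked whether
$\Ptime^R\ne\NP^R\cap\coNP^R$ for almost every $R$. Their language does not help
here, because the absence of marked cells has no short proof.
\medskip

\noindent {\bf Complementary machines.} There is a well-known obstacle. If two
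nondeterministic p-time machines accept complementary languages relative to
\emph{every} oracle, then these languages can be decided with polynomially many
queries \cite{BI,HH,Tar}. Tardos \cite{Tar} conjectured that, when only queries
are counted, the two classes coincide for random oracles as well. This would mean
that no query lower bound can answer the question. Smyth \cite{Smy}, building on
the work of Kahn, Saks and Smyth \cite{KSS}, proved an approximate version: a
function with short certificates on almost all inputs is computed on most inputs
by a shallow decision tree. The best positive result we know of is due to Ghosal,
Ishai, Korb, Kushilevitz, Lou and Sahai \cite{GIKKLS}. They obtain the separation
assuming $\UP\not\subseteq\RP$, so the hardness of their language comes from the
unrelativized world.
\bigskip

We prove the separation unconditionally, and we prove it by a query lower bound.

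\subsection{Our result}

\begin{theorem}[Informal, cf. Theorem \ref{t:main}]\label{t:informal}
For almost every oracle $R$ there is a language $L_R$ such that the following
holds.
\begin{itemize}
\item[1.] {\bf Unique witnesses.} $L_R\in\UP^R\cap\coUP^R$.
\item[2.] {\bf Hardness.} On every sufficiently big input length $N$, deciding
$L_R$ takes $2^{N^{1-o(1)}}$ queries to $R$, even for quantum algorithms with
unlimited running time.
\end{itemize}
\end{theorem}

\begin{corollary}[cf. Corollary \ref{c:main}]
For almost every $R$, $\Ptime^R\ne\NP^R\cap\coNP^R$. Moreover,
$\UP^R\cap\coUP^R\not\subseteq\BQP^R$.
\end{corollary}

\noindent {\bf Scope of the lower bound.} The language $L_R$ is hard in the worst
case. Its hard instances are rare and depend on the oracle, as one should expect
from the theorem of Smyth. The lower bound tolerates $N^{1-\epsilon}$ bits of
advice, but $N$ bits of advice make $L_R$ easy, see Section \ref{s:main}. We do
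not obtain a separation from $\Ptime^R/\mathsf{poly}$.
\bigskip

The construction needs little more than a supply of independent events which are
easy to certify and hard to predict. Taking these events from the depth hierarchy
theorem of Rossman, Servedio and Tan gives the analogous separation on each level
of the polynomial hierarchy.

\begin{theorem}[cf. Theorem \ref{t:ph}]
For almost every $R$ and every $d\ge1$,
$\Delta^{p,R}_d\ne\Sigma^{p,R}_d\cap\Pi^{p,R}_d$.
\end{theorem}

\subsection{Outline of the proof}

The proof resembles a step from the work of Pich and Santhanam on learning and
automatability \cite[Sections 4 and 5]{PS}, which builds on arguments of Razborov
and Kraj\'i\v{c}ek. They give a proof system a true statement as an axiom, namely
that one particular function $h$ is hard. The system then proves
$\ttable(g)\vee\ttable(h\oplus g)$ for every $g$, where $\ttable(f)$ is the
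$\coNP$ statement that $f$ has no small circuit. A small circuit for $g$ falsifies
the first disjunct, and substituting it leaves a short proof of the second. Thus,
once a disjunction is granted, an $\NP$ witness for one object certifies a $\coNP$
property of another.
\medskip

\noindent {\bf Axioms from the oracle.} By the Borel--Cantelli lemma, a random
oracle grants any sequence of axioms whose failure probabilities are summable. We
use the oracle to fill a table with $M$ rows and $m$ blocks in each row. A block
has exponentially many cells, of which $\lambda$ are marked on average. Call a
block \emph{full} if it has at least two marked cells. Our axioms say, for each
row $i$, that
\begin{equation}\label{e:axiom}
\bigvee_{j=1}^m\ \text{``block $j$ of row $i$ is not full''}.
\end{equation}
Two marked cells falsify a disjunct. Hence, two marked cells from each of $m-1$
blocks prove that the remaining block has at most one marked cell, and the proof
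does not look inside that block.
\medskip

\noindent {\bf Making the axioms barely true.} Such proofs exist only if some row
has $m-1$ full blocks. We also need to know that the remaining block is not empty.
Consider three kinds of rows with at least $m-1$ full blocks, according to whether
the remaining block has zero, one, or more marked cells. The second kind is at
least $\lambda$ times more likely than the first. If $m$ is big enough, it is also
$\lambda$ times more likely than the third, because the exceptional block can be
in any of $m$ positions. We choose $M$ so that rows of the second kind appear and
rows of the other two kinds do not.

An input of $L_R$ consists of such a proof and an index $a$. It asks for the $a$th
bit of the only marked cell in the remaining block. That cell witnesses both
answers, and finding it is an instance of unstructured search.
\medskip

\noindent {\bf Why the obstacle does not apply.} Suppose we fix the input first
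and condition on its being a valid proof. The remaining block is independent of
the others, so it is almost certainly full, and the machines for $L_R$ and for its
complement are likely to both accept. If we fix the oracle first, then with high
probability this happens for no input at all. The two views are compatible because
a row of full blocks is rare, but when it occurs, it serves all $m$ positions at
once. The theorem of Smyth takes the first view, one input at a time. It does not
exclude a few hard inputs chosen after the oracle.

\subsection{Related results}

Vereshchagin \cite{Ver} showed that relative to a random oracle there are disjoint
$\NP$ sets which no set in $\Ptime$ separates, and likewise for $\coNP$. These
pairs are not complementary. Bennett, Bernstein, Brassard and Vazirani \cite{BBBV}
proved $\NP\not\subseteq\BQP$ relative to a random oracle, and
$\NP\cap\coNP\not\subseteq\BQP$ relative to a random \emph{permutation}. We use
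their lower bound for search. Bitansky, Degwekar and Vaikuntanathan \cite{BDV}
ruled out fully black-box constructions of hard languages in $\NP\cap\coNP$ from
injective one-way functions. Such constructions must be correct for every
implementation of the primitive, while ours is correct with probability 1. Total
search problems relative to a random oracle are studied in \cite{TFNP}.

Three ideas in our proof have earlier sources. Ghosal et al.\
\cite{GIKKLS} turn a promise problem into a language by attaching to the instance
a proof of the promise. They use zero-knowledge proofs for an unrelativized
statement, whereas our promise is a statement about the oracle. Certifying
negative answers by exhibiting a known number of positive ones is the census
method, cf. \cite{Kad,FF}, where the number is normally supplied by advice or by
an $\NP$ oracle. We know the number in advance because a maximum of many
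independent counts can be concentrated on one value, much like the clique number
of a random graph \cite{BE}.

\subsection{Open problems}

\noindent {\bf Non-uniform hardness.} Is
$\NP^R\cap\coNP^R\not\subseteq\Ptime^R/\mathsf{poly}$ for almost every $R$? A
positive answer by our method would need superpolynomially many independent hard
instances of one length. The gap between the three kinds of rows is too small for
that.
\medskip

\noindent {\bf Exponential hardness.} Can the lower bound be improved to
$2^{\Omega(N)}$? Our inputs contain $2(m-1)$ cells, each as long as the hidden
one, and $m$ has to tend to infinity.

\section{Preliminaries}

\subsection{Oracles and query algorithms}

We write $[n]$ for $\{1,\dots,n\}$. Logarithms are binary. A random oracle is a
function $R:\{0,1\}^*\to\{0,1\}$ with independent uniform values. `For almost
every $R$' means with probability 1. A language is in $\UP^R$ if some
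nondeterministic p-time machine with oracle $R$ accepts it and has at most one
accepting path on each input. All classes we consider are closed under changing a
language on finitely many inputs.

\begin{definition}[Query algorithm]\label{d:query}
A query algorithm is a computable map which assigns to an input $y$ and an advice
string $\alpha$ a quantum circuit over a fixed finite set of gates and oracle
gates $|z,b\rangle\mapsto|z,b\oplus R(z)\rangle$.

It decides a language $L$ on length $N$ with $T$ queries and $S$ bits of advice if
there is $\alpha$, $|\alpha|\le S$, such that for every $y\in\{0,1\}^N$ the circuit
assigned to $y,\alpha$ has at most $T$ oracle gates and outputs $L(y)$ with
probability at least $2/3$. The string $\alpha$ may depend on $N$ and $R$.
\end{definition}

The size of the circuits is not restricted. Time-bounded deterministic, randomized
and quantum oracle machines are special cases of query algorithms. There are
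countably many query algorithms.

\subsection{Known lower bounds}

The first lower bound is the hybrid argument for quantum search. We include its
short proof.

\begin{lemma}[cf. \cite{BBBV}]\label{l:search}
Let $C$ be a quantum circuit with at most $T$ oracle gates, let $R_0$ be an oracle
and let $U\subseteq\{0,1\}^n$. For $u\in U$, let $R_u$ be an oracle which differs
from $R_0$ only on a set $Z_u$. If the sets $Z_u$ are pairwise disjoint, then
$$\sum_{u\in U}\Pr[C^{R_u}\text{ outputs }u]\le 8T^2+2.$$
\end{lemma}

\begin{proof}
Let $\phi_0$ and $\phi_u$ be the final states of $C$ with oracles $R_0$ and $R_u$.
In the run with $R_0$, let $w_{t,u}$ be the squared norm of the part of the state
which queries $Z_u$ at the $t$th oracle gate. Then $\sum_u w_{t,u}\le1$. Changing
the oracle gates one at a time gives $\|\phi_u-\phi_0\|\le2\sum_t\sqrt{w_{t,u}}$.
By the Cauchy--Schwarz inequality, $\sum_u\|\phi_u-\phi_0\|^2\le4T^2$.

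Let $P_u$ be the projection onto the output $u$. We have
$\|P_u\phi_u\|^2\le2\|P_u\phi_0\|^2+2\|\phi_u-\phi_0\|^2$ and
$\sum_u\|P_u\phi_0\|^2\le1$. Summing over $u$ proves the lemma.
\end{proof}

The second lower bound is needed only in Section \ref{ss:ph}. It is the
constant-depth case of the average-case bound from \cite{RST} for circuits whose
alternation pattern is opposite to that of the Sipser formula. Below, $F_s$ is the
Sipser formula or its negation.

\begin{theorem}[Rossman--Servedio--Tan \cite{RST}]\label{t:rst}
For each constant $D\ge3$ there is $\delta>0$ such that for each sufficiently big
$s$ there is a read-once formula $F_s$ with $D$ alternating layers of OR and AND
gates and an OR gate on top, with the following properties.
\begin{itemize}
\item[1.] Gates in the same layer have the same fan-in. In the bottom layer it is
$s$. In the other layers it is $2^{\Theta(s)}$ and computable in time
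$poly(s)$.\footnote{It suffices to compute the top fan-in from \cite{RST} up to
$\pm1$. One child of the top gate affects $F_s$ on a $2^{-\Omega(s)}$ fraction of
inputs, which can be absorbed in $\delta$.}
\item[2.] Every circuit of size at most $2^{2^{\delta s}}$ with $D$ alternating
layers and an AND gate on top agrees with $F_s$ on at most a $1/2+2^{-\delta s}$
fraction of inputs.
\end{itemize}
\end{theorem}

\section{Disjunctions from a random oracle}

\subsection{Blocks and rows}

The construction has one level for each $k\ge2$. The parameters of level $k$ are
$$\lambda=k^3,\qquad m=4^{\lambda},\qquad n=2^{k^4},$$
and a number of rows $M$, which is fixed in Lemma \ref{l:rows}. We write
$m_k,n_k$ when the level is not clear from the context. Note that $m\le n$.

Fix an injective p-time coding $\langle\cdot\rangle$ of tuples by strings. For
$i\in[M]$ and $j\in[m]$, the \emph{block} $(i,j)$ has one \emph{cell} for each
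$u\in\{0,1\}^n$. The \emph{value} of this cell is the number in $[0,2^n)$ with
binary digits $R(\langle k,i,j,u,t\rangle)$, $t\in[n]$. A cell is \emph{marked} if
its value is less than $\lambda$. Thus, cells are marked independently, each with
probability $\theta=\lambda/2^n$.

A block is \emph{empty}, \emph{single} or \emph{full} if it has zero, one or at
least two marked cells, respectively. The probabilities of these events are
$$p_0=(1-\theta)^{2^n},\qquad p_1=\frac{\lambda p_0}{1-\theta},\qquad
p=1-p_0-p_1.$$
We will use the estimates
\begin{equation}\label{e:est}
p_1\ge\lambda p_0,\qquad mp_1\ge\lambda,\qquad p\ge1/2.
\end{equation}
The first is immediate. The second follows from the first and from
$p_0\ge4^{-\lambda}=1/m$, which holds because $1-\theta\ge4^{-\theta}$ for
$\theta\in[0,1/2]$. For the third, the number of marked cells has mean
$\lambda\ge8$ and variance at most $\lambda$, so Chebyshev's inequality gives
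$1-p\le\lambda/(\lambda-1)^2<1/2$.

\begin{definition}[Critical and bad rows]\label{d:rows}
Row $i$ consists of the blocks $(i,1),\dots,(i,m)$.
\begin{itemize}
\item[1.] It is critical if one of its blocks is single and all others are full.
\item[2.] It is bad if all its blocks are full, or if one of them is empty and all
others are full.
\end{itemize}
A level is regular if it has a critical row and no bad row.
\end{definition}

Each row is critical with probability $g=mp_1p^{m-1}$.

\begin{lemma}\label{l:rows}
Given $k$, one can compute in time $poly(n)$ an integer $M\le4^m$ such that
$k\le Mg\le2k$.
\end{lemma}

\begin{proof}
By (\ref{e:est}), $g\ge2^{-m}\ge2^{-n}$. The number $p_0$ is obtained from
$1-\theta$ by $n$ squarings. Squaring a number in $[0,1]$ at most doubles its
absolute error. Hence, working with $O(n)$ binary digits, we can compute $p_0$,
and then $p_1$, $p$ and $g$, with absolute error at most $2^{-2n}$. This yields a
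rational number $\gamma$ with $4g/5\le\gamma\le g$.

Put $M=\lceil k/\gamma\rceil$. Then $k\le Mg\le5k/4+1\le2k$, and
$M\le2k\cdot2^m\le4^m$.
\end{proof}

From now on, $M$ is the number from Lemma \ref{l:rows}.

\begin{lemma}\label{l:regular}
For almost every $R$, all but finitely many levels are regular.
\end{lemma}

\begin{proof}
By (\ref{e:est}), the expected number of rows of level $k$ in which all blocks are
full is
$$Mp^m=Mg\cdot\frac{p}{mp_1}\le\frac{2k}{\lambda}=\frac{2}{k^2}.$$
The expected number of rows with one empty block and $m-1$ full blocks is
$$Mmp_0p^{m-1}=Mg\cdot\frac{p_0}{p_1}\le\frac{2k}{\lambda}=\frac{2}{k^2}.$$
Rows are independent, so the probability that none is critical is
$(1-g)^M\le e^{-k}$. Therefore, level $k$ fails to be regular with probability at
most $4/k^2+e^{-k}$. These bounds are summable, and the Borel--Cantelli lemma
applies.
\end{proof}

\subsection{Certificates and the language}

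On a regular level, all disjunctions (\ref{e:axiom}) are true. A certificate is an
assignment which falsifies all but one of the disjuncts in one of them.

\begin{definition}[Certificate]
A certificate of level $k$ is a tuple
$$x=\big(i,\ j,\ (u_l,v_l)_{l\in[m]\setminus\{j\}}\big),$$
where $i\in[4^m]$, $j\in[m]$ and $u_l,v_l\in\{0,1\}^n$. It is valid if $i\le M$
and, for each $l\ne j$, $u_l$ and $v_l$ are two distinct marked cells of block
$(i,l)$. The target of $x$ is the block $(i,j)$.
\end{definition}

Validity can be checked in time $poly(n)$ with oracle $R$.

\begin{lemma}[Substitution]\label{l:subst}
On a level with no bad row, the target of every valid certificate is single.
\end{lemma}

\begin{proof}
The other $m-1$ blocks of its row are full. If the target were full or empty, the
row would be bad.
\end{proof}

A pair $(x,a)$, where $x$ is a certificate and $a\in[n]$, can be written in
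fixed-length fields using
$$2m+\log m+2(m-1)n+\log n\le3mn$$
bits. Put $N_k=3m_kn_k$. We say that a length $N$ \emph{belongs to level} $k$ if
$N_k\le N<N_{k+1}$. We read each string of such a length as a pair $(x,a)$ of
level $k$ followed by padding, which is ignored. Since
$\log N_{k+1}=(1+o(1))k^4$, the lengths $N$ belonging to level $k$ satisfy
\begin{equation}\label{e:length}
n_k\le N\le n_k^{1+o(1)}.
\end{equation}

\begin{definition}[The language $L_R$]
A string of length at least $N_2$, read as $(x,a)$, is in $L_R$ if $x$ is valid
and the target of $x$ has a marked cell $u$ whose $a$th bit is 1. Shorter strings
are not in $L_R$.
\end{definition}

\section{Main theorem}\label{s:main}

\begin{theorem}[$\Ptime$ versus $\NP\cap\coNP$]\label{t:main}
For almost every oracle $R$, the following statements hold.
\begin{itemize}
\item[1.] {\bf Unique witnesses.} $L_R\in\UP^R\cap\coUP^R$.
\item[2.] {\bf Hardness.} For each query algorithm $A$ and each $\epsilon>0$,
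there are only finitely many $N$ such that $A$ decides $L_R$ on length $N$ with
$2^{N^{1-\epsilon}}$ queries and $N^{1-\epsilon}$ bits of advice.
\end{itemize}
\end{theorem}

\begin{proof}
{\bf (Item 1.)} By Lemma \ref{l:regular}, we may assume that all but finitely many
levels are regular. The irregular levels, and the lengths below $N_2$, account for
finitely many inputs. These are handled by a table.

On any other input $(x,a)$, both machines compute the level and its parameters and
check whether $x$ is valid. By Lemma \ref{l:rows} and (\ref{e:length}), this takes
deterministic polynomial time. If $x$ is not valid, the machine for $L_R$ rejects
and the machine for the complement accepts. If $x$ is valid, both machines guess
$u\in\{0,1\}^n$ and reject unless $u$ is a marked cell of the target. The first
machine then accepts iff the $a$th bit of $u$ is 1, and the second accepts iff it
is 0.

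By Lemma \ref{l:subst}, exactly one guess $u$ is a marked cell. Thus, the machines
accept $L_R$ and its complement, each with at most one accepting path.
\bigskip

\noindent {\bf (Item 2.)} There are countably many query algorithms and it
suffices to consider rational $\epsilon$, so we can fix $A$ and $\epsilon$. Let
$k$ be sufficiently big. By (\ref{e:length}), $N^{1-\epsilon}\le n/10$ for each
$N$ belonging to level $k$.

Fix such an $N$ and a string $\alpha$ with $|\alpha|\le n/10$. For a certificate
$x$ of level $k$, define a circuit $C_x$ as follows. For each $a\in[n]$, take the
circuit which $A$ assigns to advice $\alpha$ and input $(x,a)$, padded by zeros to
length $N$. If it has more than $2^{n/10}$ oracle gates, replace it by a circuit
which outputs 0. Run it $O(\log n)$ times and output the majority answer as the
$a$th bit. The number of repetitions is chosen so that error $1/3$ is reduced to
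$1/(2n)$. The circuit $C_x$ does not depend on the oracle, and it has at most
$T=2^{n/5}$ oracle gates.

Let $E_{i,j}$ be the event that row $i$ is critical and $(i,j)$ is its single
block. If $E_{i,j}$ holds, let $u_{i,j}$ be the marked cell of this block. Let
$x_{i,j}$ be the valid certificate with target $(i,j)$ which lists the first two
marked cells of each other block in the row. Let $W_{i,j}$ be the event that
$E_{i,j}$ holds and $C_{x_{i,j}}$ with oracle $R$ outputs $u_{i,j}$ with
probability at least $1/2$.

If $E_{i,j}$ holds, then $L_R(x_{i,j},a)$ is the $a$th bit of $u_{i,j}$.
Consequently,
\begin{equation}\label{e:implies}
\begin{array}{c}
\text{if $E_{i,j}$ holds and $A$ with advice $\alpha$ decides $L_R$ on length $N$}\\
\text{with $2^{n/10}$ queries, then $W_{i,j}$ holds.}
\end{array}
\end{equation}

\begin{claim}\label{c:hidden}
$\Pr_R[W_{i,j}\mid E_{i,j}]\le2^{-n/2}$.
\end{claim}

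To prove the claim, fix all oracle bits outside block $(i,j)$ so that the other
blocks of row $i$ are full. This determines $x_{i,j}$, and hence the circuit
$C=C_{x_{i,j}}$. The event $E_{i,j}$ now says just that block $(i,j)$ is single.
Conditioned on this, the block can be sampled in three independent steps.
\begin{itemize}
\item[i)] Give each cell an independent uniform value from $[\lambda,2^n)$. Call
the resulting oracle $R_0$.
\item[ii)] Choose a uniform value $v$ from $[0,\lambda)$.
\item[iii)] Choose a uniform cell $u\in\{0,1\}^n$ and change its value to $v$.
Call the resulting oracle $R_u$.
\end{itemize}
Fix the outcomes of steps i) and ii). The oracle $R_u$ differs from $R_0$ only on
the $n$ strings which store cell $u$, and these sets of strings are disjoint for
distinct $u$. By Lemma \ref{l:search}, at most $2(8T^2+2)$ cells $u$ are such that
$C^{R_u}$ outputs $u$ with probability at least $1/2$. Step iii) chooses one of
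them with probability at most $20\cdot2^{2n/5}/2^n\le2^{-n/2}$. This proves the
claim.
\medskip

We have $\sum_{i,j}\Pr[E_{i,j}]=Mg\le2k$. There are fewer than $2^{n/10+1}$
choices of $\alpha$ and, by (\ref{e:length}), at most $n^2$ choices of $N$. By
Claim \ref{c:hidden}, the probability that $W_{i,j}$ holds for some $N,\alpha,i,j$
on level $k$ is at most
$$2k\cdot2^{n/10+1}\cdot n^2\cdot2^{-n/2}\le2^{-n/4}.$$
These bounds are summable over $k$. Hence, for almost every $R$ and each
sufficiently big $k$, none of the events $W_{i,j}$ of level $k$ holds, for any $N$
and $\alpha$. On the other hand, by Lemma \ref{l:regular}, some $E_{i,j}$ does
hold. By (\ref{e:implies}), $A$ then fails on every length belonging to level $k$,
with every advice string of the allowed length.
\end{proof}

\begin{corollary}\label{c:main}
For almost every $R$, $\UP^R\cap\coUP^R\not\subseteq\BQP^R$ and, in particular,
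$\Ptime^R\ne\NP^R\cap\coNP^R$. Moreover, some language in $\NP^R\cap\coNP^R$ is
not decided by any query algorithm with polynomially many queries.
\end{corollary}

\begin{proof}
A $\BQP^R$ machine yields a query algorithm with polynomially many queries and no
advice. All statements thus follow from Theorem \ref{t:main} with $\epsilon=1/2$.
\end{proof}

The last statement of Corollary \ref{c:main} refutes the conjecture of Tardos on
the query model. It is consistent with the approximate version proved by Smyth,
which is also known as Tardos' conjecture.
\bigskip

\noindent {\bf Remark on the advice.} For our language, the bound
$N^{1-\epsilon}$ on the advice cannot be raised to $N$. By Markov's inequality,
level $k$ has more than $k^3$ critical rows with probability at most $2/k^2$.
Therefore, for almost every $R$ and each sufficiently big $k$, the critical rows
and the marked cells of their single blocks can be listed using
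$k^3(2m+n)\le N_k$ bits. With this list, $L_R$ is decidable in polynomial time on
all lengths belonging to level $k$.

\subsection{Higher levels of the polynomial hierarchy}\label{ss:ph}

Recall that $\Delta^{p,R}_d$ is the class of languages decidable in polynomial
time with an oracle from $\Sigma^{p,R}_{d-1}$, with
$\Delta^{p,R}_1=\Ptime^R$. It is contained in
$\Sigma^{p,R}_d\cap\Pi^{p,R}_d$.

\begin{theorem}\label{t:ph}
For almost every $R$ and every $d\ge1$,
$\Sigma^{p,R}_d\cap\Pi^{p,R}_d\not\subseteq\Delta^{p,R}_d$.
\end{theorem}

\begin{proof}
The case $d=1$ is Corollary \ref{c:main}. Fix $d\ge2$, and let $F_s$ and $\delta$
be given by Theorem \ref{t:rst} for $D=d+1$. We repeat the construction with a
different kind of block and new parameters. Let $s_1=2$ and $s_{k+1}=2^{s_k}$. For
each sufficiently big $k$, level $k$ has parameters
$$s=s_k,\quad \eta=2^{-\delta s},\quad q=2^{-k},\quad m=4^k,\quad p=(1-q)^2,\quad
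M=\lceil qp^{-m}\rceil.$$
Since $p^{-m}\le4^{2qm}=2^{2^{k+2}}$, we have $2kmM\le s$ for big $k$. All
parameters needed below are computable in time $poly(s)$.
\medskip

\noindent {\bf Blocks.} There are $M$ rows of $m$ blocks. A block has a red half
and a blue half, and each half consists of $k$ copies of $F_s$. The variables of
all copies are distinct oracle bits, stored at strings of length $s^2$ under a
p-time coding. A half is \emph{occupied} if at least one of its copies is true. A
block is \emph{empty}, \emph{single} or \emph{full} if zero, one or two of its
halves are occupied. Critical and bad rows are as in Definition \ref{d:rows}.

Suppose first that the values of the copies are independent fair coins. Then a
block is empty, single or full with probability $q^2$, $2q(1-q)$ or $p$,
respectively. As $p^m\le e^{-2qm}\le q$, we have $q\le Mp^m\le2q$. The expected
number of bad rows is
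$$Mp^m\left(1+\frac{mq^2}{p}\right)=Mp^m\left(1+\frac1p\right)\le10q,$$
and the expected number of critical rows is
$$Mp^m\cdot\frac{2mq(1-q)}{p}=Mp^m\cdot\frac{2}{q(1-q)}\ge2.$$

The actual values are independent as well. Applying Theorem \ref{t:rst} to
constant circuits shows that each is true with probability $1/2\pm\eta$. There are
at most $s$ copies, so their joint distribution is within statistical distance
$s\eta\le q$ of fair coins. We conclude that level $k$ has a bad row with
probability at most $11\cdot2^{-k}$, and that it has no critical row with
probability at most $e^{-2}+2^{-k}$. In particular, for almost every $R$, only
finitely many levels have a bad row.
\medskip

\noindent {\bf The language.} A certificate names a target $(i,j)$. For each half
of each other block in row $i$, it also names a copy of $F_s$ in this half and a
child of the top gate of this copy. It is valid if all the named children are
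true. A certificate has $O(\log M+ms)$ bits, and we pad it to length $s^2$. Let
$L'_R$ be the set of valid certificates whose target has its red half occupied.

The bottom gates of $F_s$ can be evaluated in time $poly(s)$, and each other layer
corresponds to a quantifier over $O(s)$ bits. Hence, validity is a
$\Pi^{p,R}_{d-1}$ predicate and being occupied is a $\Sigma^{p,R}_d$ predicate.
This shows that $L'_R\in\Sigma^{p,R}_d$. On a level with no bad row, the target of
each valid certificate is single, as in Lemma \ref{l:subst}. On such a level, a
certificate is outside $L'_R$ iff it is not valid or its target has its blue half
occupied. Thus, $L'_R\in\Pi^{p,R}_d$ for almost every $R$.
\medskip

\noindent {\bf Hardness.} Fix a $\Delta^p_d$ oracle machine $B$, that is, a
clocked deterministic machine together with a clocked $\Sigma^p_{d-1}$ oracle
machine answering its queries. The usual proof of $\Delta^p_d\subseteq\Pi^p_d$
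works for all oracles at once. By the standard translation to circuits \cite{FSS},
on each input of length $s^2$ both acceptance and rejection of $B$ are computed
from the oracle bits by circuits of size $2^{poly(s)}$ with $d+1$ alternating
layers and an AND gate on top.

Let $S_k$ be the event that $B$ decides $L'_R$ correctly on length $s_k^2$.

\begin{claim}\label{c:level}
For each sufficiently big $k$ and each setting of the oracle bits which are not
used by level $k$, the conditional probability of $S_k$ is at most $3/4$.
\end{claim}

Suppose that there is a critical row. Let $i$ be the first one and let $(i,j)$ be
its single block. Condition on $i$, $j$ and all oracle bits outside this block.
The only remaining condition on the block is that it is single. Let $x$ be the
first valid certificate with target $(i,j)$, which is now fixed. The answer of $B$
on $x$ is a function of the assignments $z_1,\dots,z_{2k}$ to the $2k$ copies in
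the block. For $b\in\{0,1\}^{2k}$, let $\pi(b)$ be the probability that $B$
accepts $x$ when the $z_t$ are independent and $z_t$ is uniform in
$F_s^{-1}(b_t)$.

Fix all the assignments except one, $z_t$. For $c\in\{0,1\}$, let $\beta_c$ be the
probability of acceptance conditioned on $F_s(z_t)=c$. Theorem \ref{t:rst} applies
to the circuits for both acceptance and rejection. So the answer of $B$ agrees
with $F_s(z_t)$ with probability $1/2\pm\eta$. Since $F_s$ is true with
probability $1/2\pm\eta$, the same probability of agreement equals
$1/2+(\beta_1-\beta_0)/2\pm\eta$. Therefore, $|\beta_1-\beta_0|\le4\eta$.

Averaging over the other assignments shows that changing one bit of $b$ changes
$\pi(b)$ by at most $4\eta$. Hence, $|\pi(b)-\pi(b')|\le8k\eta$ for all $b,b'$. In
a single block, the occupied half is red or blue with equal probability, and
$x\in L'_R$ iff it is red. It follows that $B$ is correct on $x$ with probability
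at most $1/2+4k\eta$. Adding the probability that there is no critical row bounds
the probability of $S_k$ by $e^{-2}+2^{-k}+1/2+4k\eta\le3/4$. This proves the
claim.
\medskip

For big $k$, the event $S_k$ depends only on oracle bits at strings of length
$poly(s_k)<s_{k+1}^2$. So it does not depend on the bits used by later levels. By
Claim \ref{c:level}, any $r$ consecutive events $S_k$, starting from a
sufficiently big $k$, hold simultaneously with probability at most $(3/4)^r$.
Thus, $B$ decides $L'_R$ with probability 0. As there are countably many machines
$B$ and countably many $d$, the theorem follows.
\end{proof}

\end{document}
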